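\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CI}{\mathcal I}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\M}{\mathbb M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fs}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
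\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\depth}{depth}

\title{Perfect modules and smoothing of algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: Let $X$ be a smooth projective variety over a field of characteristic zero. We prove that every Chow group $\CH_d(X)$ is generated by normal Cohen--Macaulay subvarieties that are nonsingular in codimension three. It follows that $\CH_d(X)$ is generated by smooth subvarieties for $d\leq 3$, whatever the dimension of $X$. This answers the smoothing question of Borel and Haefliger for three-dimensional cycles on sixfolds, the lowest case left open by the theorems of Hironaka, Kleiman and Koll\'ar--Voisin. The number three is optimal in both statements. The method is to replace a cycle of codimension $c$ by a perfect module of grade $c-2$.

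\section{Introduction}

In \cite{BH}, Borel and Haefliger asked whether the homology class of a subvariety of a smooth projective variety $X$ is an integral combination of classes of smooth subvarieties. We consider the stronger form of the question, for rational equivalence, in characteristic zero. Write $n=\dim X=d+c$, and call a class in $\CH_d(X)$ \emph{smoothable} if it is such a combination. Hironaka \cite{Hi} proved that all classes are smoothable when $d\leq 3$ and $2d<n$. Kleiman \cite{K1} proved that $(c-1)!$ times any class is smoothable when $d\leq c+1$, which disposes of $c=2$, $n\leq 5$. Koll\'ar and Voisin \cite{KV} then settled the whole range $2d<n$. Outside that range the answer can be negative. The first counterexample is due to Hartshorne, Rees and Thomas \cite{HRT}. Benoist \cite{Be} found counterexamples with $2d=n$, for infinitely many $d$, and Benoist and Debarre \cite{BD} found counterexamples with $c=2$, for every $d\geq 4$. These results decide every pair $(n,d)$ with $n\leq 6$ or $d\leq 3$, except for $(n,d)=(6,3)$. To our knowledge that case has remained open, and we settle it here.

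We review why the earlier methods stop there. General position arguments reduce the question to a threefold $Z$ in a sixfold $X$ with finitely many transversal double points. At such a point $Z$ is not Cohen--Macaulay. Linkage, which is Hironaka's tool, preserves this defect and so cannot remove the point. Kleiman instead resolves $\CO_Z$ by vector bundles on $X$, and takes a degeneracy locus of the last one. This produces a smooth threefold, but it recovers only $2[Z]$, because $c_c(\CO_Z)=\pm(c-1)!\,[Z]$.

Our construction is related to an idea of Mandal \cite{M}. Let $C\M^j(X)$ be the category of perfect modules of grade $j$ on $X$. Mandal shows that any sheaf of grade at least $j$ can be resolved by twisted structure sheaves of complete intersections of codimension $j$, until a module in $C\M^j(X)$ is reached. By cancelling homology with such sheaves, he proves that $C\M^j(X)$ accounts for all perfect complexes with support of grade at least $j$. Kleiman's resolution is the case $j=0$. Ours corresponds to $j=c-2$. The cycle is then a \emph{second} Chern class on a complete intersection $A$, and the factorial disappears. The price is that $A$ is singular, and most of our work concerns its singular points.

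See (\ref{nota}) for notations. We prove that, for all $d$ and $n$,
\[
\CH_d(X)\quad\text{is generated by}\quad
\left\{[V]:\ \begin{array}{l}V \text{ is normal and Cohen--Macaulay},\\ \dim\Sing V\leq d-4\end{array}\right\}
\]
(see Theorem \ref{main}). For $c\leq 2$ this is given by the methods of \cite{K1}. For $c\geq 3$ we know of no earlier statement of this kind; the subvarieties obtained from \cite{KV} by general position are in general not normal once $2d\geq n$. In particular,
\[
\text{every class in } \CH_d(X)\text{ is smoothable if } d\leq 3
\]
(see Theorem \ref{three}). Together with \cite{BD}, this determines the dimensions $d$ in which all cycles on all smooth complex projective varieties are smoothable (see Corollary \ref{iff}). We also record consequences for complex and real homology and for $K_0(X)$.

We point out what is borrowed, besides \cite{K1}. The main theorem of \cite{KV} is an input: it supplies cycles whose only singularities in codimension three are double points. Passing between maximal Cohen--Macaulay modules and ideals of codimension two is familiar from \cite{HK} and from liaison theory \cite{CDH,So}. The modules in Lemma \ref{node} represent the spinor modules of a quadric (see \cite{Kn}). Cancelling classes on a singularity to obtain modules of finite projective dimension is in the spirit of \cite{DHM,RS,Ma}. The new step is that, on a suitable hypersurface $A$, the two branches at a double point of $Z$ cancel against a subvariety of \emph{smaller} dimension. The cancellation does not change the cycle class. It makes the perfect module free at that point, so a general degeneracy locus avoids it.

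The article is organized as follows. In \S\ref{prelim} we recall the syzygy resolution and prove two local lemmas. The smoothing theorems are proved in \S\ref{MAIN}, and their implications are drawn in \S\ref{impl}. Appendix \ref{app} collects the facts on singularity categories that we use.

\section{Preliminaries}\label{prelim}

We begin by fixing terminology.

\begin{notations}\label{nota}
The field $k$ has characteristic zero. We fix a smooth, geometrically integral, projective $k$-scheme $X$ of dimension $n=d+c$, and a very ample sheaf $\CO_X(1)$ with class $h$.
\begin{enumerate}
\item A \emph{subvariety} is an integral closed subscheme. A set of negative dimension is empty. Points of schemes need not be closed.
\item A \emph{general} element of a finite-dimensional $k$-vector space is one lying in a suitable nonempty Zariski open subset. Finitely many such conditions can be met at once, since $k$ is infinite.
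\item A \emph{complete intersection} of codimension $j$ is the zero scheme $A\subseteq X$, of pure codimension $j$, of $j$ sections of some $\CO_X(m)$ with $m>0$. It is Gorenstein. A \emph{split sheaf} on $A$ is a finite direct sum of sheaves $\CO_A(i)$.
\item As in \cite{M}, $C\M^j(X)$ consists of zero and the coherent sheaves whose grade and locally free dimension both equal $j$. For $A$ as above, $C\M(A)$ denotes the $\CO_A$-modules in $C\M^j(X)$. These are the sheaves with maximal Cohen--Macaulay stalks on $A$.
\item $G_0(A)$ is the Grothendieck group of coherent sheaves on $A$. We write $\alpha\equiv\beta$ if $\alpha-\beta$ lies in the subgroup generated by split sheaves and by sheaves with support of dimension $<d$.
\item For a Gorenstein local ring $B$, we write $M\sim M'$ if $M$ and $M'$ are isomorphic in the singularity category of $B$. The shift in this category is written $M[1]$ (see Appendix \ref{app}).
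\end{enumerate}
\end{notations}

The next lemma resembles the resolution of \cite[Lemmas 2.2, 2.5]{M}, with the same complete intersection used at every step.

\begin{lemma}\label{resolve}
Let $A\subseteq X$ be a complete intersection of dimension $t$, and let $\CF$ be a coherent sheaf on $A$. There is an exact sequence
\[
0\to\CM\to\CP_{t-1}\to\cdots\to\CP_0\to\CF\to0
\]
in which the $\CP_i$ are split sheaves on $A$ and $\CM\in C\M(A)$.
\end{lemma}
\begin{proof}
Every coherent sheaf on $A$ is a quotient of a split sheaf. At each point, passing to the kernel raises the depth until it equals the depth of $\CO_A$, and then keeps it there.
\end{proof}

\begin{remark}
Mandal observes that the equations of the complete intersection can be chosen with considerable freedom \cite[Remark 2.3]{M}. We use a similar freedom in Proposition \ref{module}, to control the singularities of $A$.
\end{remark}

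\begin{corollary}\label{approx}
With $A$ and $\CF$ as in Lemma \ref{resolve}, there is $\CN\in C\M(A)$ such that $[\CN]\equiv[\CF]$ and $\CN_x\sim\CF_x$ for all $x\in A$.
\end{corollary}
\begin{proof}
Since $A$ is Gorenstein, $(-)^\vee=\mathcal Hom(-,\CO_A)$ is an exact duality on $C\M(A)$. Take $\CM$ from Lemma \ref{resolve}, apply that lemma to $\CM^\vee$, and dualize. This gives an exact sequence
\[
0\to\CM\to\CQ_0\to\cdots\to\CQ_{t-1}\to\CN\to0
\]
with $\CQ_i$ split and $\CN\in C\M(A)$. Hence $[\CN]\equiv(-1)^t[\CM]\equiv[\CF]$, and $\CN_x\sim\CM_x[t]\sim\CF_x$.
\end{proof}

\subsection{General sections and local lemmas}

We will use the following theorem, which is the main result of \cite{KV}.

\begin{theorem}[Koll\'ar--Voisin]\label{KV}
The group $\CH_d(X)$ is generated by classes $\pi_*(D_1\cdots D_l)$, where $\pi:Y\to X$ is a flat morphism from a smooth projective variety and $D_1,\dots,D_l$ are divisor classes on $Y$.
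\end{theorem}

The facts on general sections that we need are standard.

\begin{lemma}\label{bertini}
Let $U$ be a $k$-scheme of finite type, and let $\CE$ be a coherent sheaf generated by a finite-dimensional space $V$ of sections.
\begin{enumerate}
\item If $\CE$ is locally free of rank $e$, the zero scheme of a general $s\in V$ has dimension $\leq\dim U-e$. If $U$ is smooth, this scheme is smooth of pure codimension $e$.
\item Suppose $U$ is smooth and quasi-projective, and $\CE$ is locally free of rank $e$. The degeneracy scheme of $t\leq e$ general elements of $V$ has pure codimension $e-t+1$ and represents $c_{e-t+1}(\CE)$. It is smooth outside a closed set of codimension $\geq2(e-t+2)$ in $U$.
\item Let $x\in U$, and let $\bar\kappa$ be an algebraic closure of its residue field. Let $\Omega$ be a nonempty Zariski open subset of the vector space $\CE_x\otimes\bar\kappa$. A general $s\in V$ has its value at $x$ in $\Omega$.
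\end{enumerate}
In (1) and (2) the schemes may be empty.
\end{lemma}
\begin{proof}
For (1) and (2), the evaluation map from $U\times V^t$ to the total space of $\CE^t$ is smooth. Pull back the loci of given rank, and apply generic flatness and generic smoothness to the projection to $V^t$; see \cite{K2} and \cite[\S14.4]{Fu}.

For (3), the map $V\otimes_k\bar\kappa\to\CE_x\otimes\bar\kappa$ is onto. So there is a nonzero polynomial $P$ on $V$, with coefficients in $\bar\kappa$, whose nonvanishing at $s$ implies $s(x)\in\Omega$. Expand $P$ in a $k$-basis of $\bar\kappa$. It is enough that one nonzero component of $P$ does not vanish at $s$.
\end{proof}

The first local lemma provides the cancellation at a double point.

\begin{lemma}\label{node}
Let $(R,\m)$ be a regular local ring of dimension $6$ containing $\mathbb Q$. Let $\fa,\fb,\fs$ be ideals whose quotient rings are regular, of dimensions $3,3,2$. Assume that any two of these ideals generate $\m$.
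\begin{enumerate}
\item There is $f\in\fa\fb\cap\fs$ whose image in $\m^2/\m^3$ is a nondegenerate quadratic form.
\item For every such $f$, we have $R/\fa\oplus R/\fb\sim R/\fs$ over $B=R/(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix regular parameters $t_1,t_2$ of $R/\fs$. The ideal $\fb$ maps onto $(t_1,t_2)$, so it has generators $v_1,v_2,v_3$ with images $t_1,t_2,0$. Choose generators $w_1,w_2,w_3$ of $\fa$ in the same way. These six elements form a regular system of parameters of $R$, and $w_1v_2-w_2v_1+w_3v_3$ satisfies (1).

For (2), consider any expression $f=a_1b_1+a_2b_2+a_3b_3$ in which the $a_i$ and $b_i$ form a regular system of parameters. Then $B/(a_2,a_3)=R/(a_1b_1,a_2,a_3)$. So $a_2,a_3$ is a $B$-regular sequence, and there is an exact sequence
\[
0\to R/(b_1,a_2,a_3)\xrightarrow{\ a_1\ }B/(a_2,a_3)\to R/(a_1,a_2,a_3)\to0 .
\]
The middle term has finite projective dimension over $B$. Hence
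\begin{equation}\label{swap}
R/(a_1,a_2,a_3)\sim R/(b_1,a_2,a_3)[1].
\end{equation}
By symmetry, exchanging any one $a_i$ with $b_i$ has the same effect. Making the same exchange twice shows that each of these modules is isomorphic to its shift by $2$.

Now write $f=u_1v_1+u_2v_2+u_3v_3$ with $u_i\in\fa$. By nondegeneracy the $u_i$ and $v_i$ form a regular system of parameters. So $\fa=(u_1,u_2,u_3)$, and three applications of (\ref{swap}) give $R/\fa\sim R/\fb[1]$.

In $R/\fs$ we have $u_1t_1+u_2t_2=0$ and $u_3\in(t_1,t_2)$. Therefore there are $\lambda,\alpha,\beta\in R$ such that the elements
\[
p_1=u_1-\lambda v_2+\alpha v_3,\qquad p_2=u_2+\lambda v_1+\beta v_3,\qquad p_3=u_3-\alpha v_1-\beta v_2
\]
lie in $\fs$. We have $f=p_1v_1+p_2v_2+p_3v_3$, and the $p_i$ and $v_i$ form a regular system of parameters. Comparing heights gives $\fs=(p_1,p_2,p_3,v_3)$. By (\ref{swap}), applied to the new expression for $f$,
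\[
R/(p_1,p_2,p_3)\sim R/\fb[1]\sim R/\fa,\qquad R/(p_1,p_2,v_3)\sim R/\fb .
\]
Finally, $B/(p_1,p_2)=R/(p_1,p_2,p_3v_3)$ has finite projective dimension over $B$, and the sequence
\[
0\to B/(p_1,p_2)\to R/(p_1,p_2,p_3)\oplus R/(p_1,p_2,v_3)\to R/\fs\to0
\]
is exact. This proves (2).
\end{proof}

The second local lemma controls a degeneracy scheme at a singular point of the ambient space.

\begin{lemma}\label{frames}
Let $(B,\m)$ be a normal Gorenstein local domain of dimension $5$. Let $N$ be a maximal Cohen--Macaulay module of rank $r\geq2$. Let $\delta:\bigwedge^rN\to B$ be a map that is an isomorphism at all primes of height $\leq1$. For $s=(s_1,\dots,s_{r-1})\in N^{r-1}$, put
\[
I(s)=\delta(s_1\wedge\cdots\wedge s_{r-1}\wedge N).
\]
Assume that $N$ is free, or that $N\sim J$ for an ideal $J$ with $B/J$ regular of dimension $3$. Then there is a nonempty Zariski open subset $\Omega\subseteq(N/\m N)^{r-1}$ with the following property. If the class of $s$ lies in $\Omega$, then either $I(s)=B$, or $B/I(s)$ has embedding dimension $\leq3$.
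\end{lemma}
\begin{proof}
If $N$ is free, $\delta$ is an isomorphism, and we let $\Omega$ consist of the linearly independent tuples.

Suppose $N$ is not free. Then $\delta$ takes values in $\m$. Otherwise, $r$ elements of $N$ would define a map $B^r\to N$ of reflexive modules that is bijective in height $\leq1$, and hence bijective. So $\delta$ induces an alternating form $\bar\delta$ on $N/\m N$ with values in $\m/\m^2$. The embedding dimension of $B/I(s)$ is the dimension of the cokernel of $\bar\delta(\bar s,-)$. The condition that it be $\leq3$ is therefore open in $\bar s$. It remains to find one $s$ with $I(s)=J$.

For $i\geq1$ we have $\Ext^i_B(J,B)=\Ext_B^{i+1}(B/J,B)$. This is zero for $i\geq2$ and cyclic for $i=1$, because $B/J$ is Gorenstein of codimension two. A generator of $\Ext^1_B(J,B)$ gives an exact sequence
\[
0\to B\to E\to J\to0
\]
with $\Ext^i_B(E,B)=0$ for $i>0$. Thus $E$ is maximal Cohen--Macaulay of rank two, and $E\sim J\sim N$. By Lemma \ref{sing}(3), $N\cong E\oplus B^{r-2}$. Hence there is $s$ with $N/\sum Bs_i\cong J$. The map $\delta(s,-)$ induces a homomorphism $J\to B$, which is bijective in height $\leq1$. As $\Hom_B(J,B)=B$, it is multiplication by a unit. So $I(s)=J$.
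\end{proof}

\section{The Smoothing Theorems}\label{MAIN}

Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a smooth projective variety over a field of characteristic zero. For every $d$, the group $\CH_d(X)$ is generated by the classes of normal Cohen--Macaulay subvarieties $V$ of dimension $d$ with $\dim\Sing V\leq d-4$.
\end{theorem}

The proof has three steps, each stated as a proposition. They produce, in turn, a cycle with only double points, a perfect module, and a new cycle. The following definition describes the module that is needed.

\begin{definition}\label{adm}
Let $c\geq2$, and let $Z\subset X$ be a reduced closed subscheme of pure dimension $d$. An \emph{admissible pair} for $Z$ consists of a complete intersection $A\supset Z$ of codimension $c-2$, and a sheaf $\CN\in C\M(A)$, such that:
\begin{enumerate}
\item $\dim\Sing A\leq d-3$;
\item $[\CN]\equiv-[\CO_Z]$ in $G_0(A)$;
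\item if $x\in\Sing A$ and $\dim\CO_{A,x}=5$, then either $\CN_x$ is free, or $\CN_x\sim J$ for an ideal $J\subset\CO_{A,x}$ with regular quotient of dimension $3$.
\end{enumerate}
\end{definition}

Since $\dim A=d+2$, condition (1) says that $\Sing A$ has codimension $\geq5$ in $A$. So $A$ is normal, and condition (3) concerns finitely many points.

The first proposition extends the general position argument of \cite{KV} past the middle dimension.

\begin{proposition}\label{double}
Let $c\geq3$. Then $\CH_d(X)$ is generated by classes $[Z]$ of the following kind. The scheme $Z$ is the reduced image of a morphism $\nu:W\to X$, with $W$ smooth and projective of pure dimension $d$. Moreover, there is a closed set $T\subset Z$ with $\dim T\leq d-4$ such that, over $X\setminus T$:
\begin{enumerate}
\item $\nu$ is finite and unramified, and its geometric fibres have at most two points;
\item the complement of the diagonal in $W\times_XW$ is smooth of pure dimension $d-c$, or is empty.
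\end{enumerate}
\end{proposition}
\begin{proof}
By Theorem \ref{KV}, it suffices to treat a class $\pi_*(D_1\cdots D_{e+c})$, where $\pi:Y\to X$ is flat and $Y$ is smooth of dimension $n+e$. By multilinearity, we may assume that each $D_i$ is a sum of two very ample classes. Then the sections of $\CO_Y(D_i)$ separate tangent vectors and triples of distinct points. Let $W$ be the intersection of general members of the systems $|D_i|$. It is smooth of pure dimension $d$. Put $\nu=\pi|_W$. We count dimensions over $\bar k$, using Lemma \ref{bertini}(1).

Let $Y_\rho$ be the locus where $d\pi$ has rank $\rho$. Its image in $X$ has dimension $\leq\rho$, by \cite[III.10.6]{Ha}. By flatness, $\dim Y_\rho\leq\rho+e$. Hence the tangent directions of $Y$ killed by $d\pi$ form a set of dimension at most
\[
\max_\rho\,\big((\rho+e)+(n+e-\rho-1)\big)=n+2e-1 .
\]
Each $D_i$ imposes two conditions on a tangent direction. So the ramification locus of $\nu$ has dimension at most $n+2e-1-2(e+c)=d-c-1$.

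The $j$-tuples of distinct points in a fibre of $\pi$ form a scheme of dimension $\leq n+je$. For $j\leq3$, each $D_i$ imposes $j$ conditions on it. So the triples lying on $W$ form a set of dimension $\leq d-2c$.

Let $X_0\subseteq X$ be a dense open set over which $\pi$ is smooth. The pairs on $W$ lying over $X\setminus X_0$ form a set of dimension $\leq d-c-1$. Over $X_0$, the scheme of pairs on $Y$ is smooth of pure dimension $n+2e$. So the scheme of pairs on $W$ is smooth there, of pure dimension $d-c$.

Let $T$ be the closure of the images in $X$ of the three exceptional sets: the ramification locus, the triples, and the pairs outside $X_0$. Since $c\geq3$, we have $\dim T\leq d-4$, and (1) and (2) hold. The same counts show that $\nu$ is birational from each component of $W$ to its image, and that distinct components have distinct images. Thus $\pi_*[W]=[Z]$.
\end{proof}

\begin{proposition}\label{module}
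Let $c\geq3$, and let $Z$ be as in Proposition \ref{double}. Then $Z$ has an admissible pair.
\end{proposition}
\begin{proof}
Let $D$ be the reduced closure of the set of points of $X\setminus T$ whose geometric fibre under $\nu$ has two points. It is empty or of pure dimension $d-c$. If $c\geq4$, we absorb it into $T$. So we may assume that either $D=\emptyset$, or $c=3$ and $D$ has pure dimension $d-3$.

Put $\CF=\nu_*\CO_W$. Outside $T\cup D$ the map $\nu$ is a closed immersion. There $Z$ is smooth and $\CF=\CO_Z$.

\medskip\noindent\emph{Step 1: the double points.}
Let $x$ be a generic point of $D$, and let $(R,\m)$ be the strict henselization of $\CO_{X,x}$. It is regular of dimension $6$, and its residue field $\bar\kappa$ is an algebraic closure of that of $x$. Since $\nu$ is finite and unramified near $x$, with two geometric points over $x$, we have
\[
\CF_x\otimes R=R/\fa\times R/\fb .
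\]
Both factors are regular of dimension $3$, because $W$ is smooth. By Proposition \ref{double}(2), the ring $R/(\fa+\fb)$ is regular of dimension $0$. Hence $\fa+\fb=\m$, and $\CI_ZR=\fa\cap\fb=\fa\fb$.

\medskip\noindent\emph{Step 2: an auxiliary scheme.}
If $D=\emptyset$, put $\Sigma=\emptyset$. Otherwise let $\Sigma\supset D$ be the zero scheme of four general sections of a globally generated twist of $\CI_D$. By Lemma \ref{bertini}(1), $\Sigma\setminus D$ is smooth of pure dimension $d-1$, and
\[
\dim\big((\Sigma\cap Z)\setminus D\big)\leq d-4 .
\]
At a generic point $x$ of $D$, the four sections give four general elements of $\m/\m^2$. By Lemma \ref{bertini}(3), the ideal $\fs=\CI_\Sigma R$ has regular quotient of dimension $2$, and $\fa+\fs=\fb+\fs=\m$. So Lemma \ref{node} applies to $\fa,\fb,\fs$.

\medskip\noindent\emph{Step 3: the complete intersection.}
Let $A$ be the zero scheme of $c-2$ general sections of a globally generated positive twist of $\CI_Z\cap\CI_\Sigma$. We locate its singular points by Lemma \ref{bertini}.
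\begin{itemize}
\item Outside $Z\cup\Sigma$, the scheme $A$ is smooth of pure codimension $c-2$. As $\dim(Z\cup\Sigma)=d$, it follows that $A$ is a complete intersection.
\item On $\Sigma\setminus Z$ we have $c=3$, and the differential of the equation of $A$ is a general section of a twisted conormal bundle of rank $4$. It vanishes in dimension $\leq d-5$.
\item On $Z\setminus(T\cup\Sigma)$, the differentials of the equations are $c-2$ general sections of a twisted conormal bundle of rank $c$. They are dependent in dimension $\leq d-3$.
\item What remains is $T\cup(\Sigma\cap Z)$, which is the union of $D$ and a set of dimension $\leq d-4$.
\end{itemize}
So $\dim\Sing A\leq d-3$. A singular point $x$ with $\dim\CO_{A,x}=5$ is either a generic point of $D$, or a point of $Z\setminus(T\cup\Sigma)$.

At a generic point $x$ of $D$, the equation $f$ of $A$ lies in $\fa\fb\cap\fs$. By Lemmas \ref{node}(1) and \ref{bertini}(3), we may assume that its image in $\m^2/\m^3$ is nondegenerate. Then Lemma \ref{node}(2) gives
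\begin{equation}\label{cancel}
\CF_x\otimes R\ \sim\ \CO_{\Sigma,x}\otimes R\qquad\text{over } R/(f).
\end{equation}

\medskip\noindent\emph{Step 4: the cancellation.}
Apply Corollary \ref{approx} to $\CF$, and call the result $\CM\in C\M(A)$. Choose $m$ such that $\mathcal Hom(\CM,\CO_\Sigma(m))$ is globally generated, and let $\varphi$ be a general section. Adding to $\varphi$ the natural surjection $\CO_A(m)\to\CO_\Sigma(m)$, we get an exact sequence
\[
0\to\CG\to\CM\oplus\CO_A(m)\to\CO_\Sigma(m)\to0 .
\]
We claim that $\CG_x$ has finite projective dimension over $B=\CO_{A,x}$, for each generic point $x$ of $D$.

Let $\kappa$ be the residue field of $B$. Since $\dim B=5$, the claim says that $\Tor^B_6(\CG_x,\kappa)=0$. Equivalently,
\begin{equation}\label{tor}
\Tor^B_7(\varphi_x,\kappa)\ \text{is surjective}\quad\text{and}\quad\Tor^B_6(\varphi_x,\kappa)\ \text{is injective}.
\end{equation}
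These two maps depend only on the class of $\varphi_x$ in $\Hom_B(\CM_x,\CO_{\Sigma,x})\otimes\kappa$, and they depend on it linearly. Their formation commutes with the flat extension $B\to R/(f)$. So (\ref{tor}) defines a Zariski open subset $\Omega$ of
\[
\Hom_B(\CM_x,\CO_{\Sigma,x})\otimes\bar\kappa=\Hom_{R/(f)}(\CM_x\otimes R,\CO_{\Sigma,x}\otimes R)\otimes\bar\kappa .
\]
By (\ref{cancel}), we have $\CM_x\otimes R\sim\CO_{\Sigma,x}\otimes R$. By Lemma \ref{sing}(2), such an isomorphism is induced by a homomorphism of modules. Its cone is perfect, so its class lies in $\Omega$. Thus $\Omega\neq\emptyset$, and the claim follows from Lemma \ref{bertini}(3).

\medskip\noindent\emph{Step 5: the perfect module.}
Let $\CG'$ be the kernel of a surjection from a split sheaf onto $\CG$. Apply Corollary \ref{approx} to $\CG'$, and call the result $\CN$. Since $\Sigma$ and $T\cup D$ have dimension $<d$,
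\[
[\CN]\equiv-[\CG]\equiv-[\CM]\equiv-[\CF]\equiv-[\CO_Z].
\]
Also $\CN_x\sim\CG_x[-1]$ for all $x\in A$. At a generic point of $D$, the module $\CN_x$ is maximal Cohen--Macaulay of finite projective dimension, so it is free. Let $x$ be any other singular point with $\dim\CO_{A,x}=5$. Then $x\in Z\setminus(T\cup\Sigma)$, so $\CG_x\sim\CM_x\sim\CO_{Z,x}$. Hence $\CN_x\sim J$, where $J$ is the ideal of $Z$ in $\CO_{A,x}$. The quotient $\CO_{Z,x}$ is regular of dimension $3$. So $(A,\CN)$ is admissible.
\end{proof}

It remains to turn the module back into a cycle.

\begin{proposition}\label{cycle}
Let $c\geq2$, and suppose that $Z$ has an admissible pair $(A,\CN)$. Then there is a Cohen--Macaulay closed subscheme $Z'\subset A$, empty or of pure dimension $d$, such that $\dim\Sing Z'\leq d-4$ and
\[
[Z']-[Z]\in\mathbb Z\cdot h^c\qquad\text{in }\CH_d(X).
\]
\end{proposition}
\begin{proof}
Adding a split sheaf to $\CN$, or twisting $\CN$, preserves admissibility. So we may assume that $\CN$ is globally generated, of rank $r\geq2$. The rank is constant, by Definition \ref{adm}(2).

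Let $U=A\setminus\Sing A$. Then $\CN|_U$ is locally free. On the smooth scheme $U$, a sheaf supported in codimension $\geq3$ has $c_1=c_2=0$, while $c_1(\CO_Z)=0$ and $c_2(\CO_Z)=-[Z\cap U]$; see \cite[\S15.3]{Fu}. So Definition \ref{adm}(2) gives integers $a,b$ with
\begin{equation}\label{chern}
\det(\CN|_U)\cong\CO_U(a),\qquad c_2(\CN|_U)=[Z\cap U]+bh^2 .
\end{equation}
As $A$ is normal, the first isomorphism extends to a map $\delta:\bigwedge^r\CN\to\CO_A(a)$.

Take general sections $s_1,\dots,s_{r-1}$ of $\CN$, and define $Z'\subset A$ by
\[
\CI_{Z'/A}(a)=\delta(s_1\wedge\cdots\wedge s_{r-1}\wedge\CN).
\]
Then $Z'\cap U$ is the degeneracy scheme of the $s_i$. By Lemma \ref{bertini}(2), it has pure codimension $2$ and represents $c_2(\CN|_U)$. It is smooth outside a set of codimension $\geq6$ in $U$. In particular, $Z'$ has codimension $\geq2$ in $A$.

The sections define an exact sequence
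\[
0\to\CO_A^{r-1}\to\CN\to\CQ\to0,
\]
and $\depth\CQ_x\geq\dim\CO_{A,x}-1$ for all $x$. So $\CQ$ has no associated point of codimension $\geq2$. The surjection $\CQ\to\CI_{Z'/A}(a)$ induced by $\delta$ is bijective at all points of codimension $\leq1$. It is therefore an isomorphism. It follows that
\[
\depth\CO_{Z',x}\geq\dim\CO_{A,x}-2\qquad\text{for all }x\in Z'.
\]
Hence $Z'$ is Cohen--Macaulay, of pure codimension $2$ in $A$.

Now let $x\in Z'$ with $\dim\CO_{Z',x}\leq3$, so that $\dim\CO_{A,x}\leq5$. If $x\in U$, we have seen that $\CO_{Z',x}$ is regular. Otherwise $x$ is one of the finitely many points in Definition \ref{adm}(3), and $\dim\CO_{Z',x}=3$. By Lemmas \ref{frames} and \ref{bertini}(3), the ring $\CO_{Z',x}$ has embedding dimension $\leq3$. So it is regular in this case too. Thus $\dim\Sing Z'\leq d-4$.

Finally, $\dim\Sing A<d$, so the restriction $\CH_d(A)\to\CH_d(U)$ is an isomorphism. By (\ref{chern}), $[Z']=[Z]+b\,h^2\cap[A]$ in $\CH_d(A)$. The image of $h^2\cap[A]$ in $\CH_d(X)$ is a multiple of $h^c$.
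\end{proof}

We can now assemble the three steps.

\medskip\noindent{\bf The proof of Theorem \ref{main}}:
For $c=0$ there is nothing to prove, and for $c=1$ we use Bertini's theorem. For $c=2$, every subvariety $Z$ has an admissible pair: take $A=X$, and apply Corollary \ref{approx} to $\CI_Z$. For $c\geq3$, Propositions \ref{double} and \ref{module} show that $\CH_d(X)$ is generated by classes $[Z]$ such that $Z$ has an admissible pair.

So, for $c\geq2$, the group $\CH_d(X)$ is generated by $h^c$ and by the classes $[Z']$ of Proposition \ref{cycle}. The class $h^c$ is represented by a smooth linear section. Each $Z'$ is normal by Serre's criterion, so it is the disjoint union of its irreducible components. These are subvarieties of the required kind. \qed

\medskip
When $d\leq3$ the singular loci in Theorem \ref{main} are empty, and we obtain the following.

\begin{theorem}\label{three}
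Let $X$ be a smooth projective variety over a field of characteristic zero, and let $d\leq3$. Then $\CH_d(X)$ is generated by the classes of smooth subvarieties. In particular, this holds for three-dimensional cycles on sixfolds.
\end{theorem}

\section{Implications for Chow groups, homology and $K$-theory}\label{impl}

\subsection{Chow groups}

We recall the case $c=2$ of the main theorem of \cite{BD}. Let $(J,\theta)$ be the Jacobian of a very general complex curve of genus $\geq6$. Then the algebraic class $\theta^2/2\in H^4(J,\mathbb Z)$ is not an integral combination of classes of smooth subvarieties. Combining this with Theorem \ref{three} gives the following.

\begin{corollary}\label{iff}
Consider smooth projective complex varieties $X$ of dimension $n$.
\begin{enumerate}
\item For fixed $d$, all classes in $\CH_d(X)$ are smoothable for all $n$ and all $X$ if and only if $d\leq3$.
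\item For fixed $d\leq n\leq6$, all classes in $\CH_d(X)$ are smoothable for all $X$ if and only if $(n,d)\neq(6,4)$.
\end{enumerate}
\end{corollary}
\begin{proof}
The positive assertions follow from Theorem \ref{three} and, for $c\leq1$, from Bertini's theorem. For $d\geq4$, a very general Jacobian of dimension $d+2$ is a counterexample.
\end{proof}

\begin{remark}
\begin{enumerate}
\item By Theorem \ref{main}, $\CH_4(X)$ is generated by normal Cohen--Macaulay fourfolds with isolated singularities. The six-dimensional Jacobian shows that these singularities cannot always be avoided. So the bound $d-4$ in Theorem \ref{main} cannot be lowered in general.
\item Theorems \ref{main} and \ref{three} also hold for smooth quasi-projective varieties. Such a variety has a smooth projective compactification, and restriction of cycles from it is surjective.
\item We do not decide the smoothing question for $(n,d)=(7,4)$ or $(8,4)$. There our construction leaves finitely many singular points.
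\end{enumerate}
\end{remark}

\subsection{Complex and real homology}

Applying the cycle class maps of \cite{BH} to Theorem \ref{three}, we return to the original form of the question.

\begin{corollary}
Let $X$ be a smooth projective variety over $k$, and let $d\leq3$.
\begin{enumerate}
\item If $k=\mathbb C$, every algebraic class in $H_{2d}(X(\mathbb C),\mathbb Z)$ is an integral combination of classes of smooth subvarieties.
\item If $k=\mathbb R$, every algebraic class in $H_d(X(\mathbb R),\mathbb Z/2)$ is a sum of fundamental classes of real loci of smooth subvarieties.
\end{enumerate}
\end{corollary}

\subsection{$K$-theory}

Let $F_dK_0(X)$ be the subgroup generated by sheaves with support of dimension $\leq d$. Mandal's resolution shows that it is generated by perfect modules of grade $n-d$. If we allow higher grades, cyclic perfect modules with normal support are enough.

\begin{corollary}
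The group $F_dK_0(X)$ is generated by the classes $[\CO_V]$, where $V$ runs over the normal Cohen--Macaulay subvarieties of dimension $\leq d$ that are nonsingular in codimension three. In particular, $F_3K_0(X)$ is generated by structure sheaves of smooth subvarieties.
\end{corollary}
\begin{proof}
The rule $[V]\mapsto[\CO_V]$ defines a surjection from $\CH_d(X)$ to $F_dK_0(X)/F_{d-1}K_0(X)$; see \cite[Example 15.1.5]{Fu}. Apply Theorem \ref{main} and induct on $d$.
\end{proof}

\appendix
\section{Background on the singularity category}\label{app}

Let $B$ be a Gorenstein local ring. Its \emph{singularity category} $D_{sg}(B)$ is the Verdier quotient of the bounded derived category of finitely generated modules by the perfect complexes. A flat local homomorphism of Gorenstein rings induces an exact functor between these categories, and so preserves the relation $\sim$.

We rely on two theorems. First, every finitely generated module $G$ is the quotient of a maximal Cohen--Macaulay module by a submodule of finite projective dimension \cite{AB}. Second, the natural functor from the stable category of maximal Cohen--Macaulay modules to $D_{sg}(B)$ is an equivalence \cite[Theorem 4.4.1]{Bu}. They are used in the following form.

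\begin{lemma}\label{sing}
All modules below are finitely generated.
\begin{enumerate}
\item $M\sim0$ if and only if $M$ has finite projective dimension. Let $0\to M'\to M\to M''\to0$ be exact. If $M\sim0$, then $M''\sim M'[1]$. If $M'\sim0$, then $M\sim M''$. If $M''\sim0$, then $M'\sim M$.
\item If $M$ is maximal Cohen--Macaulay, every morphism $M\to G$ in $D_{sg}(B)$ to a module $G$ is induced by a homomorphism of modules.
\item Suppose $B$ is a domain. Let $E\sim N$ be maximal Cohen--Macaulay modules of ranks $e\leq r$. Then $N\cong E\oplus B^{r-e}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the definition of the quotient.

For (2), choose a surjection $M_G\to G$ from a maximal Cohen--Macaulay module, with kernel of finite projective dimension. It is an isomorphism in $D_{sg}(B)$. By the equivalence, every morphism $M\to M_G$ in $D_{sg}(B)$ is induced by a homomorphism.

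For (3), the equivalence gives $N\oplus B^i\cong E\oplus B^j$ for some $i,j$. Comparing ranks gives $j-i=r-e$, and free summands can be cancelled over a local ring.
\end{proof}

\end{document}
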